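\documentclass[reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\numberwithin{equation}{section}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\XX}{\mathbb{X}}
\newcommand{\p}{\partial}
\newcommand{\mc}[1]{\mathcal{#1}}
\newcommand{\lr}[1]{\langle #1\rangle}
\newcommand{\ls}{\lesssim}
\newcommand{\mm}{\mathfrak{m}}
\newcommand{\nr}{\mathrm{nr}}
\newcommand{\res}{\mathrm{res}}
\newcommand{\dist}{\operatorname{dist}}
\renewcommand{\Re}{\operatorname{Re}}

\begin{document}

\title[The Majorana condition in the charge class]{The Majorana condition for the Dirac-Klein-Gordon system in the charge class}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The Dirac-Klein-Gordon system in three space dimensions is shown to be globally well-posed in the critical space $L^2\times H^{\frac12}\times H^{-\frac12}$, for all masses and arbitrarily large scalar fields, provided the spinor approximately satisfies the Majorana condition. Scattering is proved for the massless system and, with a threshold of optimal exponent, for all positive masses. No angular regularity is assumed.
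\end{abstract}
\maketitle

\section{Introduction}

Let $m,M\ge0$. For a spinor $\psi:\RR^{1+3}\to\CC^4$ and a real scalar field $\phi$, the Dirac-Klein-Gordon system reads
\begin{equation}\label{DKG}
\begin{split}
-i\gamma^\mu\p_\mu\psi+M\psi&=\phi\psi,\\
\Box\phi+m^2\phi&=\overline\psi\psi,
\end{split}
\end{equation}
with the standard Dirac matrices $\gamma^\mu$ and $\overline\psi=\psi^\dagger\gamma^0$. The charge $\|\psi(t)\|_{L^2}^2$ is conserved. The critical space for the data $(\psi,\phi,\p_t\phi)(0)$ is $L^2\times H^{\frac12}\times H^{-\frac12}$, where the last two spaces are taken homogeneous if $m=0$.

Local well-posedness above this regularity is due to D'Ancona, Foschi and Selberg \cite{DFS}. For $2M>m>0$, small solutions scatter by work of Wang \cite{Wang} in a critical Besov space with angular regularity, and of Bejenaru and Herr \cite{BH} in subcritical spaces. Candy and Herr \cite{CH1,CH2} reached all $M,m>0$ and the critical Sobolev index, assuming an arbitrarily small amount of angular regularity. To our knowledge, no well-posedness result was available in the critical space itself, even for small data.

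Large solutions can be found near the Majorana condition $\psi+z\gamma^2\psi^*=0$, $|z|=1$, which is propagated by the flow and forces $\overline\psi\psi=0$, see Chadam and Glassey \cite{CG}. Bachelot \cite{Bach} perturbed these solutions in spaces of smooth decaying functions. The closest result to ours is \cite[Theorem 1.2]{CH}. Let $H^s_\sigma=(1-\Delta_{\mathbb S^2})^{-\frac\sigma2}H^s$, and assume either $s>0=\sigma$ and $2M>m>0$, or $\sigma>0=s$ and $M,m>0$. Candy and Herr prove global well-posedness and scattering for data of size at most $A$ in $H^s_\sigma\times H^{s+\frac12}_\sigma\times H^{s-\frac12}_\sigma$ with
\[
\|\psi(0)+z\gamma^2\psi^*(0)\|_{H^s_\sigma}\le\epsilon,\qquad \epsilon=c\exp(-A^\gamma).
\]
For large solutions of the cubic Dirac equation, which we do not consider, see \cite{CH,DO} and the recent paper \cite{CHN}.

We measure the distance to the Majorana condition by
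\[
\mc Q_z(\psi)=\|\psi+z\gamma^2\psi^*\|_{L^2}\|\psi-z\gamma^2\psi^*\|_{L^2}.
\]
Global well-posedness on an open set of data means that the smooth data in this set have global classical solutions, and that on each bounded time interval the flow extends to a smooth map on the whole set. Our first result places no restriction on the size of the scalar field.

\begin{theorem}\label{thm1}
There is an absolute constant $c>0$ such that, for all $M,m\ge0$ and $|z|=1$, the system \eqref{DKG} is globally well-posed on the set of data in $L^2\times H^{\frac12}\times H^{-\frac12}$ with $\mc Q_z(\psi(0))<c$. If $M=m=0$, these solutions scatter to free solutions as $t\to\pm\infty$.
\end{theorem}

The second result gives scattering for all positive masses, including the resonant range $m\ge2M$.

\begin{theorem}\label{thm2}
Let $M,m,\delta>0$ and $|z|=1$. There is $c_\delta>0$ such that, if $B\ge1$,
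\[
\|(\phi,\p_t\phi)(0)\|_{H^{\frac12}\times H^{-\frac12}}\le B\quad\text{and}\quad \mc Q_z(\psi(0))<c_\delta B^{-\delta},
\]
then the solution scatters in $L^2\times H^{\frac12}\times H^{-\frac12}$ as $t\to\pm\infty$. If the data also lie in $H^s_\sigma\times H^{s+\frac12}_\sigma\times H^{s-\frac12}_\sigma$, with $s>0=\sigma$ or $\sigma>0=s$, then global well-posedness and scattering hold in this space.
\end{theorem}

In the notation of \cite{CH}, we may thus take $s=\sigma=0$, with $\epsilon=cA^{-1}$ for global well-posedness and $\epsilon=c_\delta A^{-1-\delta}$ for scattering. Scattering fails for $\epsilon=CA^{-1}$, see Section \ref{sec:red}, so the exponent is optimal. We do not know whether the factor $B^{-\delta}$ can be dropped. Since $\mc Q_z(\psi)\le2\|\psi\|_{L^2}^2$, both theorems contain the small data problem in the critical space.

For the local theory we expand the solution to second order, as in Gubinelli's theory of controlled paths \cite{Gub}; see \cite{Gub2,CLO} for applications of this theory to dispersive equations. This reduces matters to a quadrilinear estimate for free waves. Its proof uses the null structure of \cite{DFS} and a further cancellation between the two halves of the Dirac propagator, in the spirit of \cite{MS}. Resonances are treated by an induction on scales modelled on Wolff's \cite{Wolff}. As in \cite{CH}, the global argument splits time into intervals on which the scalar field is a small potential. To count these intervals we use the flux of charge through null hypersurfaces, cf.\ \cite{GS}.

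\subsection*{Organisation of the paper}
Section \ref{sec:red} reduces the problem to small charge. In Section \ref{sec:dkg} we state the main estimates and deduce the theorems. The estimates are proved in Section \ref{sec:nr}, except for the resonant part, which is the subject of Section \ref{sec:res}.

\section{Initial reductions}\label{sec:red}

We begin with a special case of the Bogoliubov symmetry of \eqref{DKG}, see \cite{Gal,BC}.

\begin{lemma}\label{lem:sym}
Let $\mc C\psi=z\gamma^2\psi^*$ and $\mc B_\ell=\frac\ell2(1+\mc C)+\frac1{2\ell}(1-\mc C)$, $\ell>0$. Then $\mc B_\ell$ commutes with the free Dirac flow, $(\mc B_\ell\psi,\phi)$ solves \eqref{DKG} if and only if $(\psi,\phi)$ does, and $\inf_\ell\|\mc B_\ell\psi\|_{L^2}^2=\frac12\mc Q_z(\psi)$.
\end{lemma}
\begin{proof}
The map $\mc C$ is a real-linear isometric involution. Since $\gamma^\mu\gamma^2=-\gamma^2(\gamma^\mu)^*$, it commutes with $-i\gamma^\mu\p_\mu+M-\phi$. Moreover $\overline{\mc C\psi}\,\mc C\psi=-\overline\psi\psi$. Hence $\varphi=\frac12(1+\mc C)\psi$ and $\chi=\frac12(1-\mc C)\psi$ satisfy $\overline\varphi\varphi=\overline\chi\chi=0$, and $\overline\psi\psi=2\Re\overline\varphi\chi$ is unchanged by $\mc B_\ell$. Finally, $\|\mc B_\ell\psi\|_{L^2}^2=\ell^2\|\varphi\|_{L^2}^2+\ell^{-2}\|\chi\|_{L^2}^2$.
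\end{proof}

For $M,m>0$ there are smooth, exponentially decaying solutions $(e^{-i\omega t}\psi_*,\phi_*)$ with $\phi_*\ne0$ independent of time \cite{EGS}. Applying $\mc B_\ell$ with $\ell\approx A^{-1}$ gives non-scattering solutions with data of size at most $A$ and $\|(1+\mc C)\psi(0)\|_{L^2}\ls A^{-1}$, for all large $A$. This is the optimality claimed above.

Next we pass to the interaction picture, relative to a reference Dirac mass $M_0$. For Theorem \ref{thm1} we rescale to $m\in\{0,1\}$ and take $M_0=m$. For Theorem \ref{thm2} we take $M_0=M$. Implicit constants may depend on $M_0$, $m$ and fixed exponents. Put $\beta=\gamma^0$, $\alpha^j=\gamma^0\gamma^j$, $\lr\nabla_m=(m^2-\Delta)^{\frac12}$, and
\[
D=-i\alpha\cdot\nabla+M_0\beta,\qquad \zeta=2^{-\frac12}\big(\lr\nabla_m^{\frac12}\phi+i\lr\nabla_m^{-\frac12}\p_t\phi\big).
\]
Let $\mc H=L^2(\RR^3;\CC^4)\times L^2(\RR^3;\CC)$, with norm $\|\cdot\|$, inner product $(\cdot,\cdot)$ and $\lr{\cdot,\cdot}=\Re(\cdot,\cdot)$. We refer to its factors as the spinor and scalar parts. With $U(t)=(e^{-itD},e^{-it\lr\nabla_m})$, write $U(t)a=(\psi_a,\zeta_a)$ and $\phi_a=\sqrt2\Re\lr\nabla_m^{-\frac12}\zeta_a$. Then $u=U(-t)(\psi,\zeta)$ solves
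\begin{equation}\label{ode}
\dot u=\mc N_t(u,u)+\mc L_tu,
\end{equation}
where $\mc L_ta=-i(M-M_0)U(-t)(\beta\psi_a,0)$ and
\[
\mc N_t(a,b)=iU(-t)\Big(\tfrac12\beta(\phi_a\psi_b+\phi_b\psi_a),\ 2^{-\frac12}\lr\nabla_m^{-\frac12}\Re\overline{\psi_a}\psi_b\Big).
\]
The real-bilinear map $\mc N_t$ is bounded from $\mc H\times\mc H$ to $H^{-2}$, so its time integrals are defined. The form
\begin{equation}\label{sym}
\lr{\mc N_t(a,b),ic}=\tfrac12\Re\int\phi_a\overline{\psi_b}\psi_c+\phi_b\overline{\psi_a}\psi_c+\phi_c\overline{\psi_a}\psi_b\,dx
\end{equation}
is totally symmetric. For $J=[s,t]$ we set
\[
X_J(a,b)=\int_J\mc N_r(a,b)\,dr,\qquad \XX_J(a,b,c)=\int_J\mc N_r\big(X_{[s,r]}(a,b),c\big)\,dr .
\]
Given a solution $u$ and a finite union of intervals $\Sigma$, let $a^\Sigma$ be the scalar part of $\int_\Sigma\mc N_t(u,u)\,dt$. Scattering means that $u$ converges in $\mc H$ as $t\to\pm\infty$.

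\section{The Dirac-Klein-Gordon system}\label{sec:dkg}

By Lemma \ref{lem:sym} it suffices to prove the following.

\begin{theorem}\label{thm:red}
Theorems \ref{thm1} and \ref{thm2} hold with $\mc Q_z(\psi(0))$ replaced by the charge $Q=\|\psi(0)\|_{L^2}^2$.
\end{theorem}

We first collect the estimates that are needed. They are proved in Sections \ref{sec:nr} and \ref{sec:res}.

\begin{proposition}\label{prop:main}
Let $2<q\le\frac{61}{30}$. There are translation invariant seminorms $|\cdot|_J$ on $\mc H$, indexed by compact intervals, with the following properties.

\emph{(i)} $\sum_j|a|_{J_j}^q\le|a|_I^q\ls\|a\|^q$ for non-overlapping $J_j\subset I$.

\emph{(ii)} The function $t\mapsto|a|_{[s,t]}$ is right-continuous and vanishes at $t=s$.

\emph{(iii)} $\|X_J(a,b)\|\ls|a|_J\|b\|$ and $\|\XX_J(a,b,c)\|\ls|a|_J\|b\|\,|c|_J$.

\emph{(iv)} Let $M_0=m\in\{0,1\}$, and let $|I|\le1$ if $m=1$. If $u$ has charge $Q$ and is a limit in $C(I;\mc H)$ of classical solutions, then for $\Sigma,J\subset I$
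\[
|a^\Sigma|_J\ls\Big(Q^2|\Sigma|\int_J\frac{dt}{\dist(t,\Sigma)^2}\Big)^{\frac1q}\|a^\Sigma\|^{1-\frac2q}.
\]
\end{proposition}

By \eqref{sym}, in $\lr{X_J(a,b),iw}$ the seminorm may be put on any one of $a,b,w$. In $\lr{\XX_J(a,b,c),iw}$ it may be put on one of $a,b$ and on one of $c,w$.

For a function $F$ of the compact subintervals of $I$ and $0<\kappa<1$, let
\[
[F]_\kappa=[F]_{\kappa,I}=\sup N^{\kappa-1}\sum_{j=1}^N\|F(J_j)\|,
\]
the supremum being over finite non-overlapping families. This is unchanged if $F(J)$ is replaced by $\sup_{J'\subset J}\|F(J')\|$. We identify a path $u$ with its increments $u_{[s,t]}=u(t)-u(s)$. Let $V(I)$ be the space of continuous paths with $\|u\|_V=\sup\|u\|+[u]_{2/5}<\infty$, and put
\[
\|a\|_*=[a]_{2/5}+\Big[J\mapsto\sup_{r\in J}|a(r)|_J\Big]_{2/5}.
\]

\begin{lemma}\label{lem:var}
\emph{(a)} If $\kappa+\kappa'<1$, then $[FF']_{\kappa+\kappa'}\ls[F]_\kappa[F']_{\kappa'}$.

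\emph{(b)} If $\kappa'<\kappa$, then $\big[J\mapsto[F]_{\kappa',J}\big]_\kappa\ls[F]_\kappa$.

\emph{(c)} Let $\kappa+\kappa'>1$ and $|\Xi_{[s,r]}+\Xi_{[r,t]}-\Xi_{[s,t]}|\le F([s,t])F'([s,t])$. Then the sum of $\Xi$ over any partition of $J$ differs from $\Xi_J$ by $O([F]_{\kappa,J}[F']_{\kappa',J})$.

\emph{(d)} $\|a\|_*\ls\|a\|_V$, and $\|a\|_*\le|a|_I$ if $a$ is constant.
\end{lemma}
\begin{proof}
The $k$-th largest of the numbers $\|F(J_j)\|$ is at most $k^{-\kappa}[F]_\kappa$, which gives (a). It also gives (c) by Young's argument \cite{Young}: a partition with $n$ interior points has one whose removal changes the sum by $O(n^{-\kappa-\kappa'}[F]_\kappa[F']_{\kappa'})$. For (b), choose a nearly extremal family in each of $N$ intervals. The families with about $2^i$ members contribute $O(2^{i(\kappa'-1)}(2^iN)^{1-\kappa}[F]_\kappa)$, which we can sum over $i$.

For (d), let $\|a\|_V=1$. Stopping whenever the path has moved by $2^{-2k/5}$ and taking differences, we write $a=\sum_{k\ge0}a_k$, where $a_k$ is a step function with $O(2^k)$ steps and size $O(2^{-2k/5})$. For $r_j\in J_j$, (i) and H\"older's inequality give
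\[
\sum_{j\le N}|a_k(r_j)|_{J_j}\ls2^{-\frac{2k}5}\min\big\{N,2^{\frac kq}N^{1-\frac1q}\big\}.
\]
The sum over $k$ is $O(N^{3/5})$. The claim for constants follows from (i).
\end{proof}

Let $\mc X(I)$ consist of the continuous paths which have a representation
\[
u_{[s,t]}=\sum_iX_{[s,t]}\big(a_i(s),b_i(s)\big)+u^\sharp_{[s,t]},\qquad a_i,b_i\in V(I),
\]
normed by $\sup\|u\|+\inf\big(\sum_i\|a_i\|_*\|b_i\|_V+[u^\sharp]_{4/5}\big)$. By (iii), $\|u\|_V\ls\|u\|_{\mc X}$. Concatenating representations shows that $\mc X(I)$ is complete. For $I=[t_0,t_1]$ put $\mc I(u,v)(t)=\int_{t_0}^t\mc N_r(u(r),v(r))\,dr$.

\begin{lemma}\label{lem:bil}
For $u,v\in\mc X(I)$, $a,w\in\mc H$ and $J\subset I$,
\begin{gather*}
\|\mc I(u,v)\|_{\mc X}\ls\|u\|_{\mc X}\|v\|_{\mc X},\qquad\|\mc I(a,v)\|_{\mc X}\ls|a|_I\|v\|_{\mc X},\\
|\lr{\mc I(u,v)_J,iw}|\ls\|u\|_{\mc X}\|v\|_{\mc X}|w|_I.
\end{gather*}
\end{lemma}
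\begin{proof}
Let $u,v$ have norm less than one, with representations $(a_i,b_i)$ and $(a_i',b_i')$. Let $y=\mc I(u,v)$ and $w\in H^2$. Evaluating all paths at the left endpoint of $J$, define
\[
\Xi_J=\Big\langle X_J(u,v)+\sum_i\XX_J(a_i,b_i,v)+\sum_i\XX_J(a_i',b_i',u),\,iw\Big\rangle.
\]
As $\mc N_t$ maps into $H^{-2}$, we have $|\lr{y_J,iw}-\Xi_J|\le C_w|J|F_0(J)$ with $[F_0]_{2/5}<\infty$. Hence the Riemann sums of $\Xi$ over $J$ converge to $\lr{y_J,iw}$. The identity
\[
\XX_{[s,t]}(a,b,c)=\XX_{[s,r]}(a,b,c)+\XX_{[r,t]}(a,b,c)+X_{[r,t]}\big(X_{[s,r]}(a,b),c\big)
\]
shows that $\Xi_{[s,r]}+\Xi_{[r,t]}-\Xi_{[s,t]}$ is the pairing of $iw$ with
\begin{align*}
&X_{[r,t]}(u^\sharp_{[s,r]},v(s))+X_{[r,t]}(u(s),v^\sharp_{[s,r]})+X_{[r,t]}(u_{[s,r]},v_{[s,r]})\\
&\qquad+\sum_i\Big(\XX_{[r,t]}(a_i,b_i,v)+\XX_{[r,t]}(a_i',b_i',u)\Big)\Big|_s^r,
\end{align*}
where $|_s^r$ refers to the time at which the paths are evaluated. In every term we put a seminorm on $w$. We expand each difference in the second line into three terms containing one increment each. The other seminorm goes on $b_i$ if the increment is that of $a_i$, and on $a_i$ otherwise, and likewise for $a_i',b_i'$. By Lemma \ref{lem:var}(a),(d) the result is at most $F([s,t])|w|_{[s,t]}$ with $[F]_{4/5}\ls1$. Thus Lemma \ref{lem:var}(c) gives
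\[
|\lr{y_J,iw}-\Xi_J|\ls[F]_{2/3,J}|w|_J.
\]
This and (iii) imply the third estimate. They also show, by Lemma \ref{lem:var}(a),(b),(d), that $y^\sharp_{[s,t]}=y_{[s,t]}-X_{[s,t]}(u(s),v(s))$ has $[y^\sharp]_{4/5}\ls1$. In particular $[y]_{2/5}\ls1$, so $y$ has one-sided limits in $\mc H$. Being continuous in $H^{-2}$, it is continuous in $\mc H$, and the first estimate follows.

If $u=a$ is constant, only the terms $X(a,v^\sharp)$ and $\XX(a_i',b_i',a)|_s^r$ remain above. Putting the seminorm on $a$ instead of $w$, and using $\|a\|_*\le|a|_I$, gives the second estimate.
\end{proof}

This leads to a local result in which the norm of the scalar field plays no role.

\begin{theorem}\label{thm:local}
There is $\eta>0$ with the following property. Let $I=[t_0,t_1]$ with $|M-M_0||I|\le\eta$. Let $a$ be scalar with $|a|_I\le\eta$, and let $b$ be a spinor with $\|b\|^2=Q\le\eta^2$. For $\|h\|<\eta$, equation \eqref{ode} has a solution $u\in V(I)$ with $u(t_0)=a+b+h$. The path $u-a$ and all its derivatives in $h$ are bounded in $V(I)$, uniformly in $I$. The solution is classical if $u(t_0)\in H^\infty$. For $h=0$, $J\subset I$ and scalar $w$,
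\begin{equation}\label{incr}
|\lr{a^J,iw}|\ls Q|w|_I.
\end{equation}
\end{theorem}
\begin{proof}
Since $\mc N_t(a,a)=0=\mc L_ta$, the equation for $v=u-a$ is
\[
v=b+h+2\mc I(a,v)+\mc I(v,v)+\int_{t_0}^t\mc L_rv\,dr.
\]
The last term has total variation at most $\eta\sup\|v\|$. By Lemma \ref{lem:bil}, for small $\eta$ the right-hand side is a contraction on the ball of radius $5\eta$ in $\mc X(I)$. The fixed point satisfies $\|v\|_{\mc X}\le2\|b+h\|$ and is analytic in $h$, with uniform bounds. Only $\mc I(v,v)$ contributes to the scalar increments, which gives \eqref{incr}. By uniqueness in the ball, small translates of the data produce the corresponding translates of $u$. Smooth dependence on $h$ therefore implies $u\in C(I;H^\infty)$ if $u(t_0)\in H^\infty$.
\end{proof}

Classical solutions are unique and conserve the charge. By density, the solutions just constructed conserve the charge and agree on common intervals.

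\begin{proof}[Proof of Theorem \ref{thm:red}]
By time reversal we consider only $t\ge0$. In the cases where scattering is claimed, let $T=\infty$. Otherwise fix $T\in(0,1]$ with $|M-M_0|T\le\eta$. As this $T$ does not depend on the data and $Q$ is conserved, it suffices to solve on $[0,T]$.

Let $t_0=0$. Given $t_{k-1}<T$, let $a_{k-1}$ be the scalar part of $u(t_{k-1})$ and put
\[
t_k=\sup\{t<T:\ |a_{k-1}|_{[t_{k-1},t]}\le\eta\},\qquad I_k=[t_{k-1},t_k].
\]
By (ii), $t_k>t_{k-1}$. Theorem \ref{thm:local} applies on $[t_{k-1},t]$ for each $t<t_k$. Its bounds are uniform, so the solution has a limit at $t_k$, also if $t_k=\infty$, which depends smoothly on the data. It remains to show that $T$ is reached after finitely many steps. Suppose $t_N<T$. Then (ii) and (i) give
\begin{equation}\label{count}
\eta N\le\sum_{n=1}^N|a_{n-1}|_{I_n}\le CN^{1-\frac1q}\|a_0\|+\sum_{n=1}^N|a_{n-1}-a_0|_{I_n}.
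\end{equation}

\emph{The case of Theorem \ref{thm2}.} Take $q\le2+\delta$. By \eqref{incr} and (i), $\|a_k-a_j\|\ls Q(k-j)^{1-1/q}$. Expanding $n-1$ in binary, we write $a_{n-1}-a_0$ as a sum of increments $a_{2^l(i+1)}-a_{2^li}$. For each $l$ there are at most $2^{-l}N$ such increments, and each is used for at most $2^l$ values of $n$. Hence the last sum in \eqref{count} is
\[
\ls\sum_{2^l\le N}2^{-l}N\cdot Q2^{2l(1-\frac1q)}\ls QN^{2-\frac2q}.
\]
So \eqref{count} fails for $N$ a large multiple of $B^q$, provided $Q\le c_\delta B^{2-q}$.

\emph{The case of Theorem \ref{thm1}.} Take $q=\frac{61}{30}$. We show that the last sum in \eqref{count} is $O(QN)$. For $Q$ below an absolute constant, this bounds $N$ in terms of $\|a_0\|$.

Let $\ell_k=|I_k|$ and $R_{kn}=\dist(I_k,I_n)$. For each $n$, split $[0,t_{n-1}]$ into the set $\Sigma_0$ where $\dist(t,I_n)\le\ell_n$ and the sets $\Sigma_j$, $j\ge1$, where $2^{j-1}\ell_n<\dist(t,I_n)\le2^j\ell_n$. By \eqref{incr}, $\|a^{I_k\cap\Sigma_j}\|\ls Q$.

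By (i) and (iv), $|a^{I_k\cap\Sigma_0}|_{I_n}\ls Q\min\{1,\ell_k/R_{kn}\}^{1/q}$, and only pairs with $R_{kn}\le\ell_n$ occur. There are $O(N)$ such pairs with $R_{kn}\le\ell_k$, because the shorter interval determines the other up to $O(1)$ choices. For each $i\ge1$ there are $O(N)$ such pairs with $R_{kn}\approx2^i\ell_k$, because $k$ determines $n$ up to $O(1)$ choices. These terms therefore sum to $O(QN)$.

Now let $j\ge1$. There are $O(2^{11j})$ intervals $I_k$ which meet $\Sigma_j$ and have $\ell_k\ge2^{-10j}\ell_n$. If $\Sigma$ is the part of $\Sigma_j$ that they cover, (iv) gives
\[
|a^\Sigma|_{I_n}\ls Q2^{-\frac jq}2^{11j(1-\frac2q)},
\]
which is summable in $j$. Any other $I_k$ meeting $\Sigma_j$ has $\ell_k\approx2^{-i}\ell_n$ for some $i\ge10j$, and (iv) gives $|a^{I_k\cap\Sigma_j}|_{I_n}\ls Q2^{-i/q}$. Given $k,i,j$, there are $O(2^j)$ possible $n$. These terms sum to $O\big(QN\sum_j\sum_{i\ge10j}2^{j-i/q}\big)=O(QN)$, as claimed.

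\emph{Regularity.} In the setting of Theorem \ref{thm2} we have obtained a smooth map $\Phi$ from the data to $C([-\infty,\infty];\mc H)$. It commutes with translations and with the action of $SU(2)$ by rotations. The spaces $H^s$ and $H^0_\sigma$ are the Sobolev spaces of these two unitary representations. That is, $u_0$ has regularity $k+\kappa$, $0\le\kappa<1$, if and only if $g\mapsto gu_0$ is $C^k$ and, for $\kappa>0$, its $k$-th derivatives $y$ at the identity satisfy $\int\|gy-y\|^2|g|^{-3-2\kappa}dg<\infty$ near the identity. Apply the chain rule to $g\Phi(u_0)=\Phi(gu_0)$. It shows that $\Phi(u_0)$ has the same property, with the supremum in time inside the integral, and that it depends smoothly on $u_0$ in this norm. This gives the last assertion of Theorem \ref{thm2}.
\end{proof}

\section{Non-resonant interactions}\label{sec:nr}

From now on we write $M$ for $M_0$ and put $m_*=\min\{M,m\}$. Thus either $m_*>0$ or both masses vanish.

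\subsection{Decomposition}
A half-wave is a function $u=e^{\mp it\lr\nabla_{m'}}f$ with $m'\in\{M,m\}$, and $\|u\|$ denotes $\|f\|_{L^2}$. Its frequency $\xi$ has energy $E=\pm\lr\xi_{m'}$ and velocity $v=\xi/E$. Conjugation preserves velocities. The free wave $U(t)a$ consists of the half-waves $\zeta_a$ and $\Pi_\pm\psi_a$, where $\Pi_\pm=\frac12(I+\alpha\cdot v+M\beta/E)$.

We use two standard estimates. If $u$ has Fourier support in $|E|\approx\mu$ and in a cube of side $\lambda\ls\mu$, then
\begin{equation}\label{str}
\|u\|_{L^p_tL^r_x}\ls(\lambda\mu)^{\frac1p}\|u\|,\qquad\tfrac1p+\tfrac1r=\tfrac12,\quad p>2.
\end{equation}
This follows by $TT^*$ from the kernel bound $\lambda\mu/|t|$, see \cite{KT,BH}. Next, suppose $|v_1-v_2-V|\le|V|/2$ on the Fourier supports of $u_1,u_2$, for a fixed vector $V$, and that one of the supports lies in a box with sides $\ell_1\ge\ell_2\ge\ell_3$. Then Plancherel's theorem and Cauchy-Schwarz, integrating first in the direction $V$, give
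\begin{equation}\label{trans}
\|u_1u_2\|_{L^2_{t,x}}^2\ls\ell_1\ell_2|V|^{-1}\|u_1\|^2\|u_2\|^2.
\end{equation}

The function $\mc N_t(a,b)$ is a finite sum of terms with Fourier transform
\[
\sum_\pm\int_{\xi_1+\xi_2=\xi}e^{-it\Omega_\pm}\mm_\pm\,\widehat{u_1}(0,\xi_1)\widehat{u_2}(0,\xi_2),\qquad\Omega_\pm=\tau\mp\lr\xi_{m_3},\quad\tau=E_1+E_2.
\]
Here $u_1,u_2$ are half-waves of $a,b$ or their conjugates, with masses $m_1,m_2$, and $m_3$ is the mass of the output. The sign refers to the projection $\Pi_\pm$ of the output, and $\mm_-=0$ for scalar output. Put $\xi_3=-\xi$, $E_3=\mp\lr\xi_{m_3}$ and
\[
\theta_{ij}^2=1-v_i\cdot v_j=\tfrac12\big(|v_i-v_j|^2+m_i^2/E_i^2+m_j^2/E_j^2\big).
\]
For $\{i,j,l\}=\{1,2,3\}$ we have $|E_iE_j|\theta_{ij}^2\ge m_im_j$ and
\begin{equation}\label{res}
2E_iE_j\theta_{ij}^2+m_i^2+m_j^2-m_l^2=\Omega_\pm(\Omega_\pm-2E_l).
\end{equation}
For $l=3$ the right-hand side is $\Omega_+\Omega_-$. If $l$ is the scalar index, then $\mm_\pm$ is a multiple of $|E_l|^{-1/2}\Pi_i\beta\Pi_j$. The identity $\beta\Pi_j=(I-\Pi_j+M\beta/E_j)\beta$ gives the null structure $|\Pi_i\beta\Pi_j|\ls\theta_{ij}$.

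If $m_*>0$, let $\mc N^\res$ have the symbols $\chi_0(\lr\xi_{m_3}\Omega_\pm/c_*)\mm_\pm$, where $\chi_0\in C_0^\infty$ equals one near zero and $c_*$ is small. If $m_*=0$, let $\mc N^\res=0$. On the support of $\mc N^\res$ we have $|\Omega_+\Omega_-|\ls c_*$. By \eqref{res}, the three energies are then comparable, and the support is empty unless $m\ge2M$. This section concerns $\mc N^\nr=\mc N-\mc N^\res$.

We split each term smoothly into pieces $\nu$ on which
\[
|E_j|\approx\lambda_j,\qquad|\Omega_+|+m_*^2/\lambda_3\approx d_+,\qquad|\Omega_-|+m_*^2/\lambda_3\approx d_-,
\]
with dyadic parameters. On the $\pm$ part of a piece, $|\Omega_\pm|\approx d_\pm$. Let
\[
\lambda=\min\lambda_j,\quad\mu=\max\lambda_j,\quad\Lambda=\mu/\lambda,\quad d=\min\{d_+,d_-\}.
\]
Then $\max\{d_+,d_-\}\approx\lambda_3+d$, and \eqref{res} gives $\lambda_1\lambda_2\theta_{12}^2\approx d_+d_-$. There are three types of pieces:

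\smallskip
I. $\lambda_3\approx\mu$. Here $d\ls\lambda$.

II. $\lambda_3\ll\mu$ and $E_1E_2<0$. Here $|\tau|\ls\lambda$ and $d\ls\lambda$.

III. $\lambda_3\ll\mu$ and $E_1E_2>0$. Here $d\approx\mu$.
\smallskip

\noindent In all cases $d\gtrsim m_*^2/\lambda$; for type I this follows from $\theta_{12}\gtrsim m_*/\lambda$. Thus \eqref{res} yields $\lambda_i\lambda_j\theta_{ij}^2\ls d_\pm(d_\pm+\lambda_l)$, and consequently
\begin{equation}\label{null}
|\mm_\pm|^2\ls d_\pm/(\lambda\mu),
\end{equation}
with an additional factor $\Lambda^{-1}$ for type II with scalar output.

Call a dyadic pair $(\lambda,\theta)$ admissible if $\lambda\ge m_*/2$ and either $\theta=1$, or $\theta<1$ and $\lambda\theta\ge10(M+m)$. To each piece we attach an admissible pair with $\theta\approx\min\{1,(d/\lambda)^{1/2}\}$. By the bound on $\theta_{ij}$, for the sign with $d_\pm=d$, all three velocities lie within $O(\theta)$ of one unit vector, and $m_j\ls\lambda_j\theta$.

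\subsection{The seminorms}
Choose $p>2$ and $\varepsilon>0$ with $q=p/(1-\varepsilon)$. Let $\frac1p+\frac1r=\frac12$, and let $\varepsilon_0>0$ be small in terms of $\varepsilon$. Given an admissible $(\lambda,\theta)$, a dyadic $\mu'\ge\lambda$ and $\omega\in\mathbb S^2$, put
\[
W(t,x)=\lambda^4\theta^4\big(1+\lambda\theta^2|t|+\lambda|x\cdot\omega-t|+\lambda\theta|x\wedge\omega|\big)^{-20}.
\]
This weight has integral $\approx1$, and changes by a bounded factor if $\omega$ moves by $O(\theta)$. Let $u_\omega$ be a smooth projection of the half-wave $u$ to $|E|\approx\mu'$ and, if $\theta<1$, to $|v/|v|-\omega|\ls\theta$. Define
\[
A_\omega u=(|u_\omega|^2*W)^{\frac12},\qquad Sa(t)=\sup\,(\lambda/\mu')^{\varepsilon_0}(\lambda\mu')^{-\frac1p}\|A_\omega u(t)\|_{L^r_x},
\]
where the supremum is over all these parameters and the half-waves $u$ of $a$.

The weight $W$ is essentially constant on spatial balls of radius $\lambda^{-1}$. Local orthogonality therefore gives
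\begin{equation}\label{cubes}
|u_\omega|^2*W\ls\sum_{\mathbf k}|u_{\omega,\mathbf k}|^2*W,
\end{equation}
where $\mathbf k$ runs over frequency cubes of side $\lambda$. The angular projections have uniformly integrable kernels. Hence $\|A_\omega u(t)\|_{L^r_x}^2$ is dominated, uniformly in $\theta$ and $\omega$, by the Hardy-Littlewood maximal function in $t$ of $\sum_{\mathbf k}\|u_{\mu',\mathbf k}(t)\|_{L^r_x}^2$. Using \eqref{str} and summing $p$-th powers over $\lambda\le\mu'$ and $\mu'$, we obtain $\|Sa\|_{L^p(\RR)}\ls\|a\|$. We set
\[
|a|_J^\nr=\inf\Big\{\sum_i\|Sa_i\|_{L^p(J)}^{1-\varepsilon}\|a_i\|^\varepsilon:\ a=\sum_ia_i\Big\},
\]
over finite decompositions. These seminorms satisfy (i) by Minkowski's inequality. They satisfy (ii) because $t\mapsto|a|_{[s,t]}^\nr$ is increasing and an infimum of continuous functions.

\begin{proposition}\label{prop:quad}
For $J=[s,t]$,
\[
\Big|\int_J\big(X^\nr_{[s,t']}(a,b),\mc N^\nr_{t'}(a',b')\big)\,dt'\Big|\ls|a|_J^\nr\|b\|\,|a'|_J^\nr\|b'\|.
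\]
\end{proposition}

It suffices to prove this when the Fourier transforms are bounded and compactly supported away from zero. For such data the decomposition into pieces converges in $\mc H$, uniformly in time. Taking $(a',b')=(a,b)$ gives $\|X_J^\nr(a,b)\|\ls|a|_J^\nr\|b\|$. If $\mc N^\res=0$, the bound on $\XX$ in (iii) then follows from \eqref{sym} and density.

\subsection{Two pieces}
Fix a piece, and let $u_j$ now be localised to $|E|\approx\lambda_j$. Dividing the symbol of the $\pm$ part by $-i\Omega_\pm$ defines a function $G^\pm(t)$ whose derivative $\dot G^\pm$ is that part. Put
\[
G=G^++G^-,\qquad Y=Y_\nu(u_1,u_2)=\sum_\pm d_\pm^{-\frac12}\|\dot G^\pm\|_{L^2_{t,x}}.
\]
To estimate $Y$ we may replace $\widehat{u_j}$ by $|\widehat{u_j}|$ and use \eqref{null}. Decompose into cubes of side $\lambda$ and apply \eqref{str} with $p=4$, or, for type III, \eqref{trans} with $|V|\approx1$. This gives
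\begin{equation}\label{Y}
Y\ls\Lambda^{-\frac14}\|u_1\|\|u_2\|,
\end{equation}
except for type II with spinor output, where we only get $Y\ls\|u_1\|\|u_2\|$.

We also need bounds at fixed time. Insert partitions of unity at scale $\theta$ in the directions of $v_1,v_2$, with centres $\omega_1,\omega_2$. Only pairs with $|\omega_1-\omega_2|\ls\theta$ occur, and $\xi$ then points within $O(\theta)$ of $\pm\omega_1$. Let $\p$ be a non-trivial product of the operators $\lambda\,\omega_1\cdot\nabla_\xi$ and $\lambda\theta\,\omega_1\wedge\nabla_\xi$. For the sign with $d_\pm=d$ we have
\begin{equation}\label{symb}
|\p(v_j,m_j/E_j)|\ls\theta\lambda/\lambda_j,\qquad|\p(E_j-\omega_1\cdot\xi_j)|\ls\lambda\theta^2.
\end{equation}
For $\theta\approx1$ these are the usual symbol bounds. For $\theta\ll1$, regard the functions as homogeneous in $(\xi_j,m_j)$. On the ray $\xi_j\wedge\omega_1=0=m_j$, the functions $v_j-\omega_1$ and $m_j/E_j$ vanish, and $E_j-\omega_1\cdot\xi_j$ vanishes to second order. This gives \eqref{symb}. Since $\Pi_++\Pi_-=I$ and $\Omega_--\Omega_+=2\lr\xi_{m_3}$, we deduce for both signs that $|\p\Omega_\pm|\ls d_\pm$, and that $\p\mm_\pm$ obeys \eqref{null}. All cutoffs have bounded $\p$-derivatives.

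Now decompose $u_1,u_2$ smoothly into boxes $K_1,K_2$ of dimensions $\lambda\times\lambda\theta\times\lambda\theta$, with long side along $\omega_1$. By the symbol bounds, both $d_\pm^{1/2}U(t)G^\pm$ and $d_\pm^{-1/2}U(t)\dot G^\pm$ have the form
\begin{equation}\label{box}
(\lambda\mu)^{-\frac12}\sum H,\qquad|H|\ls(|u_{1,K_1}|*\widetilde W)(|u_{2,K_2}|*\widetilde W).
\end{equation}
The sum is over directions and boxes, and $\widetilde W(x)$ is a rapidly decreasing, $L^1$-normalised weight adapted to the dual box. Terms with different directions are almost orthogonal. For fixed directions and type I, one factor has $O(1)$ boxes and the terms are again almost orthogonal. For types II and III, each $K_1$ meets $O(1)$ boxes $K_2$ and conversely.

By \eqref{symb}, the space-time Fourier support of $u_{j,K}$ lies in a translate of the box dual to $W$, so $|u_{j,K}|^2\ls|u_{j,K}|^2*W$. Bessel's inequality gives $\sum_K|u_{j,K}|^2\ls|u_{j,\omega_j}|^2*\widetilde W$. Altogether,
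\begin{equation}\label{h}
\begin{gathered}
d_\pm^{\frac12}\|G^\pm(t)\|+d_\pm^{-\frac12}\|\dot G^\pm(t)\|\ls h(t),\\
h(t)^2=\frac1{\lambda\mu}\sum_{\omega_1,\omega_2}\|A_{\omega_1}u_1(t)\,A_{\omega_2}u_2(t)\|_{L^2_x}^2.
\end{gathered}
\end{equation}
As $d_\pm\gtrsim\lambda\theta^2$, the function $h$ varies by a bounded factor on intervals of length $1/d_\pm$. Since $\int\sup_xW\,dt\ls\lambda^3\theta^2$, we have $h^2\ls d\Lambda^{-1}\|u_1\|^2\|u_2\|^2$. By H\"older's inequality, \eqref{cubes}, and \eqref{str} for $u_2$ in $L^r_tL^p_x$,
\begin{equation}\label{hJ}
\|h\|_{L^2(J)}\ls\Lambda^{\varepsilon_0}\|Sa\|_{L^p(J)}\|u_2\|.
\end{equation}

Let $\nu'$ be a piece of $\mc N^\nr(a',b')$, with primed notation, and put
\[
\mc J=\int_J\big(G(t')-G(s),\dot G'(t')\big)\,dt',\qquad L=\Lambda\Lambda'.
\]
This vanishes unless $\lambda_3\approx\lambda_3'$ and the outputs are both spinors or both scalars.

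\begin{lemma}\label{lem:pair}
Let $\|a\|,\|a'\|\le1$. Then $|\mc J|\ls YY'$ and, with absolute constants $c_0,C_0>0$,
\[
|\mc J|\ls\min\Big\{L^{\varepsilon_0}\|Sa\|_{L^p(J)}\|Sa'\|_{L^p(J)},\ L^{-c_0},\ L^{C_0}\Big(\frac d{d'}+\frac{d'}d\Big)^{-\frac12}\Big\}\|u_2\|\|u_2'\|.
\]
\end{lemma}
\begin{proof}
Normalise $\|u_2\|=\|u_2'\|=1$. Parts with different signs are orthogonal.

\emph{Step 1: the local bound.} Fix a sign. By \eqref{h}, if $|J|d_\pm\le1$ then $\int_J\|\dot G^\pm\|\ls\|h\|_{L^2(J)}$, and otherwise $\sup_J\|G^\pm\|\ls\|h\|_{L^2(J)}$. The same holds for $G'$. Integration by parts exchanges $G$ and $G'$ up to a product of increments, so we may assume $d'_\pm\le d_\pm$. If $|J|d_\pm'\le1$, we bound $\dot G'^\pm$ in $L^1(J)$. Otherwise both functions are bounded and $\|G^\pm\|\|\dot G'^\pm\|\ls hh'$. In either case $|\mc J|\ls\|h\|_{L^2(J)}\|h'\|_{L^2(J)}$, and \eqref{hJ} gives the first bound in the minimum. The same integration by parts gives $|\mc J|\ls YY'$, since $\|G^\pm\|_{L^\infty_tL^2_x}+d_\pm^{1/2}\|G^\pm\|_{L^2_{t,x}}\ls Y$.

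\emph{Step 2: separated modulations.} Let $\Gamma=\min\{L^{-1/2},L^{C_0}(d/d'+d'/d)^{-1/2}\}$. For all $t_1,t_2$,
\begin{equation}\label{corr}
|(G^\pm(t_1),G'^\pm(t_2))|+(d'_\pm)^{-1}|(G^\pm(t_1),\dot G'^\pm(t_2))|\ls\Big(\frac{dd'}{d_\pm d'_\pm}\Big)^{\frac12}\Gamma.
\end{equation}
The first alternative in $\Gamma$ follows from the uniform bound on $h$. For the second, pair the Fourier transforms in $L^1\times L^\infty$. The Fourier transform of $\sum H$ in \eqref{box} is $O(1)$ in $L^\infty$ and $O(\mu^3\theta^2)$ in $L^1$. Here $\lambda\theta^2\ls d$, and all frequencies agree with $\lambda_3$ up to powers of $L$.

By \eqref{corr}, all boundary terms are $O(\Gamma)$. It remains to consider
\[
\mc J_0=\sum_\pm\int_J(G^\pm,\dot G'^\pm)\,dt'.
\]
The time frequencies of the integrands are $\tau'-\tau=\Omega'_\pm-\Omega_\pm$. Suppose $d_+\not\approx d'_+$ or $d_-\not\approx d_-'$. Then $|\tau-\tau'|\gtrsim\max\{d,d'\}$, and also $|\tau-\tau'|\gtrsim d'_\pm$ whenever $d'_\pm\gg d_\pm$. A bounded function with spectrum outside $(-\varrho,\varrho)$ has integrals at most $C\varrho^{-1}$ times its supremum. Hence \eqref{corr} gives $|\mc J_0|\ls\Gamma$.

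\emph{Step 3: comparable modulations.} Let $d_\pm\approx d'_\pm$ for both signs. We must show $|\mc J_0|\ls L^{-c_0}$. Integrating by parts, we may assume $\Lambda\le\Lambda'$. Since $|\mc J_0|\ls YY'$, by \eqref{Y} we may assume that $\nu'$ is of type II with spinor output. Then \eqref{box} and \eqref{str} give
\[
\sum\|H'\|_{L^3_tL^{3/2}_x}\ls(\lambda'\mu')^{\frac13},\qquad\sum\|H\|_{L^{3/2}_tL^3_x}\ls\Lambda^{\frac32}(\lambda\mu)^{\frac23},
\]
as each direction contains $O(\Lambda^3)$ boxes. Therefore $|\mc J_0|\ls\Lambda^2\Lambda'^{-1/6}$. It is now enough to prove $|\mc J_0|\ls\Lambda^{-1/4}$. This follows from \eqref{Y} unless $\nu$ is also of type II, which we assume. Then $\lambda\approx\lambda'$ and $\theta\approx\theta'$.

For type II we have $\sum\|u_{1,K_1}\|\|u_{2,K_2}\|\ls1$ over the interacting boxes. So we may suppose that each of the four waves is supported in one box. As $\theta_{12}\approx\theta/\Lambda$, \eqref{symb} shows that the velocities of $u_1,u_2$ lie within $O(\theta/\Lambda)$ of a unit vector $\omega$. Likewise those of $u_1',u_2'$ lie within $O(\theta/\Lambda')$ of some $\omega'$. Put $\varsigma=\Lambda^{-1/2}$.

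If $|\omega-\omega'|\gg\varsigma\theta$, regroup the factors in $HH'$ as translates of $u_1u_1'$ and $u_2u_2'$. By \eqref{trans}, $\int|HH'|\ls\lambda^2/\varsigma$. Hence $|\mc J_0|\ls\varsigma^{-1}\Lambda^{-1}=\varsigma$.

If $|\omega-\omega'|\ls\varsigma\theta$, we add the two signs. The factor $\chi_0$ vanishes for type II, so $U(t)\dot G=i\beta F$, where $F$ is a bounded space-time multiplier applied to the product of the scalar and the spinor half-wave. Thus
\[
|\mc J_0|=\Big|\int_J(RF,F')\,dt'\Big|,\qquad R=\beta(D(\xi)-\tau)^{-1}\beta=\frac{\tau-\alpha\cdot\xi+M\beta}{\lr\xi_M^2-\tau^2}.
\]
Let $P_\pm=\frac12(I\pm\alpha\cdot\omega)$. On both spinor half-waves $|P_-\Pi|\ls\varsigma\theta$. So \eqref{str} with $p=4$ gives
\[
\|F\|_{L^2_{t,x}}\ls\mu^{-\frac12}(\lambda\mu)^{\frac12}=\lambda^{\frac12},\qquad\|P_-F\|_{L^2_{t,x}}\ls\varsigma\theta\lambda^{\frac12},
\]
and the same for $F'$. On the Fourier support of $F$ we have $|\lr\xi_M^2-\tau^2|\approx\lambda^2\theta^2$ and $|\xi\wedge\omega|+M\ls\lambda\theta$. Also
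\[
|\tau-\omega\cdot\xi|=\Big|\sum_{j=1,2}E_j(1-\omega\cdot v_j)\Big|\ls\mu(\theta/\Lambda)^2\le\varsigma\lambda\theta^2.
\]
Since $P_+\beta P_+=0$ and $P_+(\alpha\cdot\xi)P_+=(\omega\cdot\xi)P_+$, it follows that
\[
|P_+RP_+|\ls\varsigma/\lambda,\qquad|P_\pm RP_\mp|\ls1/(\lambda\theta),\qquad|P_-RP_-|\ls1/(\lambda\theta^2).
\]
Therefore $|\mc J_0|\ls\varsigma$ in this case as well.
\end{proof}

\subsection{Summation}
Lemma \ref{lem:pair} gives no decay in $d$. The next lemma shows that a given frequency of $u_2$ matters for only a few values of $d$. It replaces angular regularity.

\begin{lemma}\label{lem:tree}
Fix $u_1,u_2$ and $\lambda_1,\lambda_2,\lambda_3$. For each piece $\nu$ there is a decomposition $u_2=\sum_{l\ge0}u_2^{\nu,l}$ into half-waves with disjoint Fourier supports such that
\[
\sum_\nu\|u_2^{\nu,l}\|^2\ls(1+l)^2\|u_2\|^2,\qquad\sum_\nu Y_\nu(u_1,u_2^{\nu,l})^2\ls\Lambda^32^{-l}\|u_1\|^2\|u_2\|^2.
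\]
\end{lemma}
\begin{proof}
Let $\|u_1\|=\|u_2\|=1$ and $\vartheta=(d_+d_-/\lambda_1\lambda_2)^{1/2}\approx\theta_{12}$. Each dyadic size of $\vartheta$ belongs to $O(1)$ pieces, and $\vartheta\gtrsim\theta/\Lambda$. There are $O(1)$ pieces with $\vartheta\ls m_*/\min\{\lambda_1,\lambda_2\}$, and for these we put $u_2^{\nu,0}=u_2$. On all others the directions $\omega_j=v_j/|v_j|$ satisfy $C_1^{-1}\vartheta\le|\omega_1-\omega_2|\le C_1\vartheta$ and $|v_j-\omega_j|\ll\vartheta$.

Let $\varpi_j$ be the probability measure on $\mathbb S^2$ given by the distribution of $\omega_j$ under $|\widehat{u_j}|^2$. Decompose the sphere into caps of radius $c\vartheta$, with $c$ small. Each output frequency comes from $O(\Lambda^2)$ pairs of caps. Suppose that in each cap a set $Z\subset\mathbb S^2$ is covered by $O(1)$ balls of radius $\delta\vartheta$, $\delta\le1$, and let $u_2^Z$ be the part of $u_2$ with directions in $Z$. Then \eqref{null} and \eqref{trans}, with $|V|\approx\vartheta$ and $\ell_1\ell_2\ls\lambda_2^2\delta\vartheta$, give
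\begin{equation}\label{Z}
Y_\nu(u_1,u_2^Z)^2\ls\Lambda^3\delta\,(\varpi_1\times\varpi_2)\{\omega_2\in Z,\ |\omega_1-\omega_2|\approx\vartheta\}.
\end{equation}
We enlarge $C_1$ to cover the constants here.

Let $f_\omega(t)$ be the $\varpi_2$-measure of the closed ball of radius $t$ about $\omega$, and put
\[
Z_l(\vartheta)=\big\{\omega:\ f_\omega(2C_1\vartheta)>2^{-l},\quad f_\omega(2^{-l}\vartheta)<\tfrac12f_\omega(2C_1\vartheta)\big\}.
\]
These sets increase with $l$, and $Z_0$ is empty. Their union has full measure because $\varpi_2$ has no atoms. Let $u_2^{\nu,l}$ be the part of $u_2$ with directions in $Z_{l+1}\setminus Z_l$.

Fix $\omega$ and consider the scales $\vartheta$ with $\omega\in Z_l(\vartheta)$. Among them $f_\omega(2C_1\vartheta)$ exceeds $2^{-l}$, and it halves whenever $\vartheta$ decreases by the factor $2^{l+1}C_1$. So there are $O(l^2)$ such scales, which gives the first bound.

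For the second, split the complement of $Z_l(\vartheta)$ into the light points, where $f_\omega(2C_1\vartheta)\le2^{-l}$, and the rest. If $\omega_2$ is light and $|\omega_1-\omega_2|\le C_1\vartheta$, then $f_{\omega_1}(|\omega_1-\omega_2|)\le2^{-l}$. For fixed $\omega_1$, the set of $\omega_2$ with this last property has measure at most $2^{-l}$. Now sum \eqref{Z} over $\vartheta$, with $\delta=1$.

The remaining points satisfy $f_\omega(2^{-l}\vartheta)\ge\frac12f_\omega(2C_1\vartheta)>0$. A cap cannot contain three of them at mutual distances above $2^{1-l}\vartheta$: their small balls would be disjoint and contained in the large ball of each. Hence \eqref{Z} applies with $\delta=2^{-l}$, and we sum over $\vartheta$ again.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:quad}]
Normalise all four vectors, and apply Lemma \ref{lem:tree} to $u_2$ and $u_2'$. Fix $l,l'$, the ratio $d/d'$, and the ratios of all frequencies to $\lambda_3$. We sum each bound of Lemma \ref{lem:pair} over $d$ and $\lambda_3$ by Cauchy-Schwarz. The sum of $|\mc J|$ is then at most a constant times $(1+l)(1+l')$ times each of
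\[
L^{\varepsilon_0}\|Sa\|_{L^p(J)}\|Sa'\|_{L^p(J)},\qquad L^{-c_0},\qquad L^{C_0}\Big(\frac d{d'}+\frac{d'}d\Big)^{-\frac12},\qquad L^{\frac32}2^{-\frac{l+l'}2}.
\]
Take the geometric mean with weights $1-\varepsilon$, $\varepsilon-2\varepsilon_0$, $\varepsilon_0$, $\varepsilon_0$. For small $\varepsilon_0$ the power of $L$ is negative, so we can sum over all remaining parameters. This bounds the integral by
\[
\|Sa\|_{L^p(J)}^{1-\varepsilon}\|a\|^\varepsilon\|b\|\cdot\|Sa'\|_{L^p(J)}^{1-\varepsilon}\|a'\|^\varepsilon\|b'\|.
\]
Linearity in $a$ and $a'$ completes the proof.
\end{proof}

\subsection{The field of a distant source}
We now prove Proposition \ref{prop:main}(iv). Here $\mc N^\res=0$, so $|\cdot|_J=|\cdot|_J^\nr$. Write $a=a^\Sigma$ and $\rho=\mathbf 1_\Sigma\overline\psi\psi$.

For a classical solution, the current $j^0=|\psi|^2$, $j^k=\psi^\dagger\alpha^k\psi$ is conserved. If $|\omega|=1$ and $P_\pm=\frac12(I\pm\alpha\cdot\omega)$, then $j^0\pm\omega\cdot j=2|P_\pm\psi|^2$, and $\beta$ interchanges the ranges of $P_\pm$. Thus $|\overline\psi\psi|^2\le2j^0(j^0-\omega\cdot j)$. Let $f$ be Lipschitz with $|\nabla f|=1$ almost everywhere. The flux $\int(j^0-\nabla f\cdot j)\,dy$ through the part of the graph $t=f(y)+c$ over $I$ is at most $Q$. By Cauchy-Schwarz,
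\begin{equation}\label{flux}
\int_\RR\Big(\int|\rho|(f(y)+c,y)\,dy\Big)^2dc\le2Q^2|\Sigma|.
\end{equation}
This passes to limits of classical solutions.

Up to a constant, $\widehat{\zeta_a}(0,\xi)=\lr\xi_m^{-1/2}\int e^{it\lr\xi_m-ix\cdot\xi}\rho\,dx\,dt$. For $m=0$, \eqref{flux} with $f=\omega\cdot y$ and Plancherel's theorem in one variable give
\[
\sup_\omega\int_0^\infty\lr{k}_m|\widehat{\zeta_a}(0,k\omega)|^2\,dk\ls Q^2|\Sigma|.
\]
The same holds for $m=1$, after expanding $e^{it(\lr k_1-k)}$ in a power series on the interval $I$ of length at most one. Let $\phi_\omega$ be obtained from $\phi_a$ by the spatial multiplier which defines $(\zeta_a)_\omega$. Then
\begin{equation}\label{ray}
\sup_t\|\phi_\omega(t)\|_{L^2}^2\ls\theta^2Q^2|\Sigma|.
\end{equation}

Next, $\phi_a(t)=\int\lr\nabla_m^{-1}\sin((t-t')\lr\nabla_m)\rho(t')\,dt'$. The kernel of this propagator is the Kirchhoff kernel plus a function bounded by $Cm^2$. Fix $t\in J$ with $R=\dist(t,\Sigma)>0$. By \eqref{flux} with $f=\pm|x-y|$, for $|t'-t|\le R/2$ we can write $\phi_a=\phi'+\phi''$ with
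\begin{equation}\label{cone}
\sup_x\int_{|t'-t|\le R/2}|\phi'(t',x)|^2\,dt'\ls Q^2|\Sigma|R^{-2},\qquad|\phi''|\ls m^2Q|\Sigma|.
\end{equation}
These bounds survive the projection, which has an integrable spatial kernel.

The function $(\zeta_a)_\omega$ is $\mu'^{1/2}$ times the convolution of $\phi_\omega$ with an $L^1$-normalised space-time Schwartz kernel at scale $1/\mu'$. Hence $(A_\omega\zeta_a)^2\ls\mu'|\phi_\omega|^2*W$. We have
\[
\int\sup_{t'}W\,dx\ls\lambda,\qquad\int_{|t'|\ge R/2}\sup_xW\,dt'\ls\lambda^3\theta^2(\lambda\theta^2R)^{-2}.
\]
Use \eqref{cone} for times within $R/2$ of $t$, and \eqref{ray} for all other times. The term $\phi''$ occurs only if $m=1$, and then $|\Sigma|,R\le1\ls\lambda$. We obtain
\[
\|A_\omega\zeta_a(t)\|_{L^\infty_x}^2\ls\lambda\mu'Q^2|\Sigma|R^{-2}.
\]
Interpolation with $\|A_\omega\zeta_a(t)\|_{L^2_x}\ls\|a\|$ gives $Sa(t)^p\ls Q^2|\Sigma|R^{-2}\|a\|^{p-2}$. Integrating over $J$ proves (iv).

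This completes the proof of Proposition \ref{prop:main}, and hence of both theorems, unless $m\ge2M_0>0$. In particular, Theorem \ref{thm1} is proved.

\section{Resonant interactions}\label{sec:res}

Let $m\ge2M>0$. We start with a model problem at unit scale. Let $\Omega=\sum_{j=1}^3\Phi_j(\xi_j)$ on the plane $\xi_1+\xi_2+\xi_3=0$, $\xi_j\in\RR^3$, with smooth $\Phi_j$. For $\mm\in C_0^\infty$ put
\[
T[\chi](f_1,f_2,f_3)=\int\chi(t)\int e^{it\Omega}\,\mm\,f_1(\xi_1)f_2(\xi_2)f_3(\xi_3)\,d\xi_1\,d\xi_2\,dt.
\]
Assume that on the support of $\mm$, for all $\{i,j,l\}=\{1,2,3\}$,
\begin{equation}\label{curv}
\det\Phi_l''\ne0,\qquad(\nabla\Phi_i-\nabla\Phi_l)\cdot(\Phi_l'')^{-1}(\nabla\Phi_j-\nabla\Phi_l)\ne0.
\end{equation}
This says that $\Omega$ has non-vanishing rotational curvature as a function of $(\xi_i,\xi_j)$. We use two standard consequences, see \cite[Chapter XI, \S3]{Stein}. They hold uniformly in $\tau\in\RR$ and over compact families of $\Phi_j$ and $\mm$.

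\smallskip
(R1) The kernel $|\mm|\,\delta(\Omega-\tau)$ defines a bounded operator from $L^{4/3}$ to $L^4$.

(R2) For $\chi\in C_0^\infty(\RR\setminus\{0\})$ and $R>0$, the kernel $\mm\int\chi(t/R)e^{it(\Omega-\tau)}dt$ defines an operator of norm $O(R^{-1})$ on $L^2$.

\begin{lemma}\label{lem:model}
For non-overlapping intervals $I_1,\dots,I_N$ and functions of unit $L^2$ norm,
\[
\sum_j|T[\mathbf 1_{I_j}](f,g,h_j)|\ls N^{\frac13},\qquad\sum_j|T[\mathbf 1_{I_j}](f,g_j,h_j)|\ls N^{\frac12}\log^2(2N).
\]
\end{lemma}
\begin{proof}
A bump on $J$ is a $C^1$ function supported in $J$ with $|\chi|+|J||\chi'|\ls1$. By (R1), the form with kernel $|\mm|\delta(\Omega-\tau)$ is bounded on $L^{4/3}\times L^{4/3}\times L^\infty$ and its permutations. By interpolation it is bounded on $L^2\times L^2\times L^2$. Since $\|\widehat\chi\|_{L^1}\ls1$, the forms $T[\chi]$ are uniformly bounded for all bumps.

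\emph{Step 1: almost orthogonality.} Let $w[\chi;f,h]\in L^2$ represent the functional $T[\chi](f,\cdot,h)$. Let $\chi$ be a bump on $J$. Let $\chi_1,\dots,\chi_n$ be bumps on non-overlapping intervals of equal length, all at distance at least $R$ from $J$. We claim that
\begin{equation}\label{ao}
\Big|\Big(\sum_jw[\chi_j;f',h_j],\,w[\chi;f,h]\Big)\Big|\ls n^{\frac12}|J|/R,
\end{equation}
and by symmetry the same holds in each slot.

Products of $L^2$ functions are integrable. Hence $w[\chi;f,h]$ is a superposition of the functions $e^{it_0\Phi_2-ix_0\cdot\xi_2}$, $t_0\in J$, with total mass $O(|J|)$. A space-time translation reduces each of these to $t_0=x_0=0$, changing $f'$ and the $h_j$ unitarily. We must then bound $\int(v(t),H(t))\,dt$, where
\[
v(t)=\int e^{it\Omega}\,\mm\,f'\,d\xi_1\in L^2_{\xi_3},\qquad H(t)=\sum_j\chi_j(t)\overline{h_j},
\]
and $H$ is supported in $|t|\ge R$. By (R2), the part of $v$ with $|t|\approx2^k$ has a time Fourier transform of size $O(2^{-k})$ in $L^2$. Also $\|\widehat H\|_{L^1L^2}^2\ls\|H\|_{L^2L^2}\|\p_tH\|_{L^2L^2}\ls n$. Summing over $2^k\gtrsim R$ proves \eqref{ao}.

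\emph{Step 2: one scale.} Let $A(n)$ be the supremum of the norms of the operators $\sum_{j\le n}T[\chi_j](\cdot,\cdot,h_j)$, over bumps on non-overlapping intervals of equal length. Divide $32n$ such intervals into $32$ consecutive groups of $n$, with operators $B_1,\dots,B_{32}$. If $|i-i'|\ge2$, then \eqref{ao} gives $\|B_i^*B_{i'}\|+\|B_iB_{i'}^*\|\ls n^{1/2}$. The Cotlar-Stein lemma, applied to even and odd $i$ separately, yields $A(32n)\le2A(n)+Cn^{1/4}$. As $32^{1/4}>2$, we get $A(n)\ls n^{1/4}$.

\emph{Step 3: all scales.} By a Whitney decomposition, $\mathbf 1_{I_j}$ is a sum of bumps on intervals of dyadic length whose doubles lie in $I_j$. After splitting into $O(1)$ families, we may assume that the doubles are disjoint and that each $I_j$ contains at most one interval of each length. Let $B_k$ now collect the terms with intervals of length $2^k$. Then $\|B_k\|\ls N^{1/4}$ by Step 2, and \eqref{ao} with $n=1$ gives
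\[
\|B_k^*B_{k'}\|+\|B_kB_{k'}^*\|\ls N^22^{-|k-k'|}.
\]
The Cotlar-Stein lemma gives $\|\sum B_k\|\ls N^{1/4}\log(2N)$, which proves the first estimate.

For the second, let $x_j$ be the supremum of $\|T[\chi](f,\cdot,\cdot)\|$ over the Whitney bumps of $I_j$. The Cotlar-Stein lemma on $I_j$ alone gives
\[
\|T[\mathbf 1_{I_j}](f,\cdot,\cdot)\|\ls\sum_k\min\{x_j,2^{-|k|/2}\}\ls x_j\log(2N)+N^{-1}.
\]
Choose nearly extremal bumps, on $J_j\subset I_j$, and functions $g_j,h_j$. Then $\sum x_j\ls\|\sum w_j\|$, where $w_j$ represents the corresponding functional of $f$. By \eqref{ao}, $|(w_j,w_{j'})|\ls|J_j|/\dist(J_j,J_{j'})$. Among the intervals at least as long as $J_j$, the $i$-th nearest on either side is at distance $\gtrsim i|J_j|$. Hence $\|\sum w_j\|^2\ls N\log(2N)$, and the second estimate follows.
\end{proof}

\begin{lemma}\label{lem:res}
We have $\|\mc N_t^\res(a,b)\|\ls\|a\|\|b\|$. For non-overlapping $I_1,\dots,I_N$ and unit vectors $a,b,b_j$,
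\[
\sum_j\|X_{I_j}^\res(a,b)\|\ls N^{\frac13},\qquad\sum_j\|X^\res_{I_j}(a,b_j)\|\ls N^{\frac12}\log^2(2N).
\]
\end{lemma}
\begin{proof}
On the support of the symbol, \eqref{res} shows that all $|E_j|$ are comparable to some $\lambda$, and that $\theta_{ij}\ls1/\lambda$. Thus $|\mm_\pm|\ls\lambda^{-3/2}$. Decompose into sectors with $|E|\approx\lambda$ and aperture $1/\lambda$. Each sector interacts with $O(1)$ others and has volume $O(\lambda)$, which gives the first claim.

It suffices to prove the other two claims uniformly for one triple of sectors. For the first of them this is Cauchy-Schwarz. For the second, the norm of $X^\res_{I_j}(a,\cdot)$ is comparable to its supremum over sectors. If a sector $\mathbf s$ is nearly extremal for $N_{\mathbf s}$ indices, we use $\sum N_{\mathbf s}^{1/2}\|a_{\mathbf s}\|\ls N^{1/2}$.

Let $\omega$ be the direction of the sectors. Rescale time and the frequency $\xi\cdot\omega$ by $\lambda$, and replace $E_j$ by $\lambda(E_j-\omega\cdot\xi_j)$. By \eqref{symb}, we obtain forms $T$ as above in a compact family, with $|\Omega|\ls c_*$ on the support. As $\lambda\to\infty$ the phases converge to $(|\xi_\perp|^2+m_j^2)/(2\xi_\parallel)$. For all $\lambda\le\infty$ their Hessians are definite. Where $\Omega=0$ we have $\sum E_j=0=\sum E_jv_j$. So the velocities are collinear, and so are the $\nabla\Phi_j$, which are their images under one affine map.

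If $m>2M$ and $\Omega=0$, then \eqref{res} gives $|E_iE_j|\theta_{ij}^2=\frac12|m_l^2-m_i^2-m_j^2|>m_im_j$. Hence the $\nabla\Phi_j$ are distinct, also in the limit $\lambda=\infty$. For small $c_*$, \eqref{curv} therefore holds on the support, and Lemma \ref{lem:model} applies.

If $m=2M$, then $\Omega=0$ forces equal velocities, and opposite energy signs in the projections $\Pi_i,\Pi_j$. In that case $\Pi_i\beta\Pi_j=0$. Decompose dyadically according to $|\nabla\Phi_1-\nabla\Phi_2|\approx\varrho\ls c_*^{1/2}$, where the symbol is $O(\varrho)$. Localise to balls of radius $\varrho$; again each interacts with $O(1)$ others. Rescale frequencies by $\varrho$ and time by $\varrho^{-2}$. This gives $\varrho\cdot\varrho^{-2}\cdot\varrho^{3/2}=\varrho^{1/2}$ times a form $T$. As $\varrho\to0$, its phases converge, modulo affine terms which cancel in $\Omega$, to $\xi\cdot A\xi/(2e_j)$ with $A$ definite, $e_j\ne0$ and $\sum e_j=0$. Their gradients satisfy $\sum e_j\nabla\Phi_j=0$ and are distinct on the support. So \eqref{curv} holds, and we apply Lemma \ref{lem:model} and sum over $\varrho$.
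\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:main} for $m\ge2M>0$]
Choose $\kappa>0$ with $\frac1q<\frac12-9\kappa$. Let $|\cdot|_J^\nr$ be the seminorms of Section \ref{sec:nr} for an exponent $q_1>2$ with $\frac1{q_1}>\frac12-\kappa$. Define
\[
r_J(a)=\sup_{\|b\|\le1}[X^\res(a,b)]_{\frac12+\kappa,J},\qquad|a|_I=|a|_I^\nr+\sup\Big(\sum_jr_{J_j}(a)^q\Big)^{\frac1q},
\]
where the last supremum is over non-overlapping $J_j\subset I$.

Given $N$ intervals $J_j$, choose a nearly extremal vector and family for each $r_{J_j}(a)$. By Lemma \ref{lem:res}, the families with about $n$ members contribute at most
\[
Cn^{\kappa-\frac12}\min\big\{(Nn)^{\frac12+\kappa},Nn^{\frac13}\big\}\|a\|
\]
to $\sum_jr_{J_j}(a)$. Sum over dyadic $n$, using the first bound for $n\le N^4$ and the second otherwise. This gives $\sum_jr_{J_j}(a)\ls N^{1/2+9\kappa}\|a\|$, and (i) follows. Since $\mc N^\res_t$ is bounded on $\mc H$, the second summand in $|a|_{[s,t]}$ is Lipschitz in $t$, which gives (ii).

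The bound on $X$ in (iii) is immediate. For $\XX$, by \eqref{sym} we must bound the integral in Proposition \ref{prop:quad} with $\mc N$ in place of $\mc N^\nr$. That proposition handles the term with two non-resonant factors. For the others we use
\[
[X^\res(a,b)]_{\frac12+\kappa,J}+[X^\nr(a,b)]_{\frac1{q_1},J}\ls|a|_J\|b\|.
\]
If at least one of the two paths $G,G'$ is resonant, their orders add up to more than one. Lemma \ref{lem:var}(c), applied to $\Xi_{[t_1,t_2]}=(G_{[s,t_1]},G'_{[t_1,t_2]})$, then bounds the integral by $|a|_J\|b\|\,|a'|_J\|b'\|$. This proves (iii). Part (iv) does not concern these masses.
\end{proof}

\end{document}
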